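\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Weak turbulence in the Schwartz class]
{Generic weak turbulence in the Schwartz class for trapped cubic NLS}
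\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study defocusing cubic NLS on $\R^4$ in a harmonic trap with two double
frequencies whose ratio is Diophantine. We show that for a residual set of data
in the Schwartz topology the high Sobolev norms grow at a polynomial rate along
a sequence of times. In fact every solution with subpolynomial growth is
unstable in one fixed norm, under perturbations which tend to zero in all norms.
The proof uses a shadowing theorem which requires no stability assumption.
\end{abstract}
\maketitle

{\em \small Msc: 35Q55, 35B40}

\section{Introduction and main result}

This paper is about the long time behaviour of infinitely smooth solutions to
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u=Hu+|u|^2u,\quad t\in\R,\quad z=(x,y)\in\R^2\times\R^2,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $H=H_x+H_y$, $H_x=-\Delta_x+|x|^2$ and $H_y=-\Delta_y+\omega^2|y|^2$.
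We assume that $\omega>0$ is Diophantine: for some $c>0$ and some integer $\nu$,
\begin{equation}\label{dio}
|j_1+j_2\omega|\ge c|j|^{-\nu},\quad \forall j\in\Z^2\setminus\{0\}.
\end{equation}
This holds for almost every $\omega$, and for every algebraic irrational. The
operator $H$ has discrete spectrum, and the equation is autonomous, defocusing
and energy critical.

The norms $\|f\|_{\cH^s}=\|H^{s/2}f\|_{L^2}$ define the topology of the Schwartz
space $\cS=\cS(\R^4)$. By \cite{J}, every $u_0\in\cH^1$ gives a unique global
solution, whose $L^6_{t,z}$ norm on a bounded time interval is bounded in terms
of $\|u_0\|_{\cH^1}$. The usual Strichartz argument then propagates all the
higher norms, and shows that the flow is continuous on $\cS$. The energy
controls only the $\cH^1$ norm. Let us call a Schwartz solution
\emph{subpolynomial} if, in the standard Sobolev spaces,
\begin{equation}\label{subpol}
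\|u(t)\|_{H^s}=O(t^\varepsilon)\hbox{ as }t\to+\infty,
\quad\forall s>0,\ \forall\varepsilon>0.
\end{equation}

Bourgain \cite{B} asked whether defocusing NLS on a torus has solutions with
unbounded Sobolev norms, and conjectured that \eqref{subpol} always holds there.
Arbitrarily large finite growth was found in \cite{CKSTT}, \cite{GK}, and
unbounded orbits on $\R\times\mathbb T^d$ in \cite{HPTV}. Recently Chen
constructed unbounded orbits on $\mathbb T^2$, first for $H^s$ data \cite{C1}
and then, as announced in \cite{C2}, for $C^\infty$ data close to small one
dimensional ones, with a polynomial rate. For harmonic traps we refer to
\cite{PTV} for upper bounds, to \cite{HT} for partial confinement, and to
\cite{Ch}, \cite{FR}, \cite{M} for growth caused by a time dependent external
perturbation.

A further question is whether growth is the \emph{typical} behaviour of smooth
solutions. G\'erard and Grellier \cite{GG} proved that it is Baire generic in
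$C^\infty$ for the cubic Szeg\H o equation, by using complete integrability.
Hani \cite{H} showed how unbounded orbits follow from a strong form of
instability near a dense set of solutions. To our knowledge, genericity in the
smooth topology was not known for any non-integrable NLS with discrete spectrum.

\subsection{The Schwartz topology and main result}
We answer this question for \eqref{NLS}.

\begin{theorem}\label{main}
There is a residual set $\mathcal G\subset\cS$ such that for every
$u_0\in\mathcal G$ there is $\alpha>0$ for which the solution to \eqref{NLS}
satisfies
\[
\limsup_{t\to+\infty}\,t^{-\alpha s}\|u(t)\|_{H^s}=\infty
\quad\hbox{for all large }s.
\]
\end{theorem}

We deduce it from the following instability result. It applies for instance to
the zero solution, to all standing waves, and to every solution whose orbit is
bounded in $\cS$. No smallness is required.

\begin{theorem}\label{instab}
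There is $s_0=s_0(\omega)$ with the following property. For every subpolynomial
solution $u$ there are Schwartz solutions $u_n$ and times $t_n\ge0$ such that
\[
u_n(0)\to u(0)\hbox{ in }\cS,\qquad
(1+t_n)^{-1}\|u_n(t_n)\|_{\cH^{s_0}}\to\infty .
\]
\end{theorem}

\begin{remark}
The topology is the main difficulty. In a fixed space $\cH^s$, Baire's argument
asks for a perturbation whose $\cH^s$ norm gets multiplied by a large constant,
and the data it produces have finite regularity. In $\cS$ the perturbation must
be small in $\cH^k$ with $k$ arbitrarily large, while $s_0$ stays fixed. Hence
mass has to travel from frequency $R$ to frequency $R^K$ with $K$ arbitrarily
large, and the loss must be a power of the final frequency which is independent
of $K$. The same difficulty separates \cite{C2} from \cite{C1}.
\end{remark}

The solutions of \cite{C2} are special, but they grow in every $H^s$, $s>1$, and
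along all times. Theorem \ref{main} concerns generic data of any size, but it
gives only a $\limsup$, and the range of $s$ depends on $u_0$. Our proof uses
both planes and the condition \eqref{dio}. It does not cover lower dimensions or
the isotropic trap.

\subsection{Resonant averaging and strategy of proof}
Let $U(t)=e^{-itH}$ and $W(q,p)f=e^{i(p\cdot z-p\cdot q/2)}f(z-q)$. The operators
$W$ commute with the nonlinearity, and
\begin{equation}\label{gal}
U(t)W(q(0),p(0))=W(q(t),p(t))U(t)\quad\hbox{if }\
\dot q_j=2p_j,\ \ \dot p_j=-2\omega_j^2q_j,
\end{equation}
where $(\omega_1,\dots,\omega_4)=(1,1,\omega,\omega)$. For
$\theta\in(\R/\pi\Z)^2$ put
\[
U_\theta=e^{-i\theta_1H_x-i\theta_2H_y/\omega},\qquad
\cT_\theta(f_1,f_2,f_3)=U_\theta^{-1}
\big(U_\theta f_1\,\overline{U_\theta f_2}\,U_\theta f_3\big).
\]
Let $\bar\cT$ be the mean of $\cT_\theta$ in $\theta$, and write
$\cT_\theta(g)=\cT_\theta(g,g,g)$. For $a>0$, the function $aU(t)g$ solves
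\eqref{NLS} if and only if $i\partial_tg=a^2\cT_{(t,\omega t)}(g)$. The averaged
equation $i\partial_\tau g=\bar\cT(g)$ is a version of the continuous resonant
equation of \cite{FGH}, \cite{GHT}. Its solitons are the phase space translates
of the ground state of $H$.

In Section \ref{sec:acc} we place three solitons on alternate sides of a line in
the $x$ plane. They move towards the line and never meet each other. We show
that a test wave which runs along the line is trapped between them, and gains
energy until its frequency reaches $R^K$. In Section \ref{sec:app} we turn this
into a small approximate solution $w$ of \eqref{NLS}, accurate to any order. By
\eqref{gal} we can put it on a circle of radius $R$ in the $y$ plane. There it
stays away from the given solution $u$, so $u+w$ is an approximate solution as
well.

The time involved is a power of $R$, and nothing is known about the stability of
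$u$. The error may therefore be amplified exponentially. The next result removes
this obstruction.

\begin{theorem}\label{shadow}
For every integer $k\ge1$ there is $A>0$ with the following property. Given
constants $(C_m)_{m\ge0}$, let $\Lambda$ be large enough, $0\le T\le\Lambda$, and
let $v\in C^1([0,T];\cS)$ satisfy on $[0,T]$
\[
\|v\|_{\cH^m}+\|\partial_tv\|_{\cH^m}\le C_m\Lambda^{m+1}\quad\forall m,
\qquad \|i\partial_tv-Hv-|v|^2v\|_{\cH^4}\le\Lambda^{-A}.
\]
Then there is a Schwartz solution $u$ to \eqref{NLS} with
\[
\|u(0)-v(0)\|_{\cH^k}+\sup_{[0,T]}\|u(t)-v(t)\|_{L^2}\le\Lambda^{-k}.
\]
\end{theorem}

The proof rests on two observations. First, the linearized equation differs from
a unitary one only by a term $\varrho v$ with $\varrho$ real. Hence it can be
stabilized by a real potential, with polynomially many Fourier modes. Second,
each mode of this potential is the interference pattern of two very weak and
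very fast beams, which can be stored in the initial datum. By \eqref{dio}, each
portion of a beam crosses the support of $v$ only once during $[0,T]$.

Several general ideas are borrowed. The category argument is that of \cite{H},
\cite{GG}. Section \ref{sec:acc} uses the positive commutator method of
\cite{Ho}, and growth was deduced from a commutator estimate for a resonant
average in \cite{M}. Cancelling an error by the quadratic effect of fast
oscillations is the principle of convex integration \cite{DS}, and fast
particles serve as controls in \cite{G}.

For integer $m$ we use freely that
\[
\|f\|_{\cH^m}\sim\sum_{|\alpha|+|\beta|\le m}\|z^\alpha\partial^\beta f\|_{L^2}
\sim\|f\|_{H^m}+\|\langle z\rangle^mf\|_{L^2}.
\]
An \emph{exponent} denoted by $C$ depends only on $\omega$. The constants
implicit in $\lesssim$ and $O(\cdot)$ may depend on every fixed parameter, but
not on the large parameters $R$ and $\Lambda$. A quantity is \emph{negligible} if
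it is $O(R^{-n})$ for every $n$.

\section{Acceleration by three solitons}\label{sec:acc}

This section takes place in $L^2(\R^2_x)$. Fix an integer $K\ge5$, let $R$ be
large, and set $N=R^K$, $D=2\sqrt{\log N}$, $L=\log^2R$. For $j\in\{0,+,-\}$ let
\[
q_0=(0,D),\quad p_0=(0,-R),\qquad q_\pm=(\pm R,-D),\quad p_\pm=(0,R\pm\sqrt R),
\]
and $q_j(t)=q_j\cos2t+p_j\sin2t$. These orbits satisfy
\begin{equation}\label{apart}
|q_i(t)-q_j(t)|\ge\sqrt R,\quad\forall t,\ \forall i\ne j.
\end{equation}
Consider the bounded self-adjoint operator
\[
\mathsf h=\sum_j\int_{-\pi/4}^{\pi/4}e^{itH_x}e^{-|x-q_j(t)|^2}e^{-itH_x}\,dt .
\]
Conjugation by $e^{-itH_x}$ replaces $x$ by $x\cos2t+\xi\sin2t$ in a Weyl
symbol. In the time $r=\tan2t$ of the lens transform the orbits become straight
lines, and we get $\mathsf h=\Op(h)$ with
\begin{equation}\label{symbol}
h(x,\xi)=\frac12\sum_j\int_\R
\exp\Big(-\frac{|x-q_j+r(\xi-p_j)|^2}{1+r^2}\Big)\frac{dr}{1+r^2}.
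\end{equation}
Let $f$ be the function $e^{iR^4x_1-R^{3/4}|x|^2/2}$ normalized in $L^2$, and let
$P$ be the Fourier projection in $x$ on $\{|\xi|\ge N/2\}$.

\begin{proposition}\label{acc}
For $R$ large there is $\tau_0\in[0,N^{10}]$ such that
$\|Pe^{-i\tau_0\mathsf h}f\|_{L^2}\ge N^{-12}$.
\end{proposition}

We begin with the classical flow of $h$. On $\{\xi_1>0\}$ we use the coordinates
\begin{equation}\label{coord}
\rho=-\frac{Rx_1}{\xi_1},\qquad b=x_2-\frac{x_1\xi_2}{\xi_1},\qquad
\varphi=\frac{R\xi_2}{|\xi|},\qquad\lambda=\log|\xi| .
\end{equation}
The first three are, up to scaling, the time, the height and the angle at which
the line $x+r\xi$ crosses $\{x_1=0\}$. Put
\[
d=D-\rho,\qquad \ell_0=b,\qquad \ell_\pm=-b\mp\varphi,\qquad
\tilde\rho=\rho-\frac{b\varphi}{2|\xi|},
\]
\[
\Omega=\{\xi_1>0,\ \ d-\ell_j\ge1\ \forall j,\ \ \rho\ge-3,\ \
R^3\le|\xi|\le2N\}.
\]
Since $2\ell_0+\ell_++\ell_-=0$, at least one $\ell_j$ is nonnegative, and on
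$\Omega$ we have $1\le d\le D+3$ and $|\rho|+|b|+|\varphi|\lesssim D$. We write
$\dot a=\{a,h\}=a_x\cdot h_\xi-a_\xi\cdot h_x$.

\begin{lemma}\label{classical}
On $\Omega$ we have
\begin{equation}\label{happrox}
h=\frac{\sqrt\pi}{2|\xi|}\sum_je^{-(d-\ell_j)^2}(1+\varepsilon_j),
\end{equation}
where the $\varepsilon_j$ and all their derivatives in the coordinates
\eqref{coord} are $O(R^{-1/4})$. Moreover, for $R$ large,
\begin{equation}\label{escape}
h\ge N^{-6},\qquad \min(\dot\lambda,\dot{\tilde\rho})\ge\frac{Rh}{5|\xi|^2}
\qquad\hbox{on }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
In the $j$-th integral of \eqref{symbol} take as variable the first component
$\sigma=x_1-q_{j,1}+r\xi_1$ of the vector in the exponent, and cut smoothly at
$|\sigma|\sim L$. For $|\sigma|\ge L$ we have $\sigma^2/(1+r^2)\gtrsim L^2$, so
this part is negligible together with its derivatives. It can be put in
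$\varepsilon_j$, because $e^{-(d-\ell_j)^2}\ge N^{-C}$. For $|\sigma|\le2L$ we
have $r=\rho/R+(q_{j,1}+\sigma)/\xi_1=O(D/R)$, and the second component equals
\[
b+(q_{j,1}+\sigma)\xi_2/\xi_1-q_{j,2}-rp_{j,2}=\pm(d-\ell_j)+O(R^{-1/3}).
\]
Also $\xi_1=|\xi|(1-\varphi^2/R^2)^{1/2}$. These expansions can be differentiated
in the coordinates \eqref{coord}, and integration in $\sigma$ gives
\eqref{happrox}. Let $G=\sum_je^{-(d-\ell_j)^2}$. Since some $\ell_j\ge0$, we
have $G\ge e^{-d^2}\ge e^{-(D+3)^2}$, and hence $h\ge N^{-6}$.

The only nonzero brackets between the coordinates are
\[
\{\lambda,\rho\}=R|\xi|^{-2},\qquad\{\rho,\varphi\}=R\varphi|\xi|^{-2},\qquad
\{b,\varphi\}=R|\xi|^{-1}.
\]
They give
\begin{equation}\label{dots}
\dot\lambda=\frac R{|\xi|^2}h_\rho,\qquad
\dot{\tilde\rho}=\frac R{|\xi|^2}\Big(-h_\lambda+\frac{bh_b+\varphi h_\varphi}2
+\frac{b\varphi}{|\xi|}h_\rho\Big).
\end{equation}
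The bound for $\dot\lambda$ follows from $G_\rho\ge2G$. By \eqref{happrox}, the
last parenthesis is
\[
\frac{\sqrt\pi}{2|\xi|}\Big(G+\sum_j\ell_j(d-\ell_j)e^{-(d-\ell_j)^2}+o(G)\Big).
\]
At most two terms of the sum are negative. If $\ell_j<0$ and
$X=2d|\ell_j|+\ell_j^2$, the corresponding term has modulus at most
$Xe^{-X}e^{-d^2}\le G/e$. We conclude since $1-2/e>1/5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{acc}]
{\bf Step 1. The calculus.} For a positive function $m$, write $a\in S(m)$ if
$|\partial_x^\alpha\partial_\xi^\beta a|\lesssim mR^{|\alpha|/4-|\beta|/2}$ for
all $\alpha,\beta$. After a dilation, $S(1)$ is the standard semiclassical class
with parameter $R^{-1/4}$, and $f$ is the coherent state centered at
$X_0=(0,0,R^4,0)$. We use the $L^2$ boundedness and the composition theorems for
this class \cite[Chapter 4]{Z}. The $n$-th term in the expansion of a product is
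local, and maps $S(m_1)\times S(m_2)$ to $S(R^{-n/4}m_1m_2)$. All our weights are
bounded by powers of $R$. Hence we can truncate each expansion at an order for
which the remainder is $O(N^{-30})$ as an operator on $L^2$. We write $\equiv$
for equality modulo such operators.

These rules also apply to products of $\mathsf h$ with symbols supported in
$\Omega$. Indeed the part $|r|\le R^{-1/2}$ of \eqref{symbol} belongs to $S(1)$.
The other part is bounded with all its derivatives, and is negligible with them
within distance $R$ of $\Omega$. Its contribution is negligible, by integration
by parts in the composition integral.

On $\Omega$ the derivatives $\partial_x^\alpha\partial_\xi^\beta$ of the
coordinates \eqref{coord} are $O(DR^{-|\beta|})$. So a positive function $m$
belongs to $S(m)$ on $\Omega$ as soon as each of its derivatives in these
coordinates is bounded by $m$ times a power of $\log R$. In particular
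$h\in S(h)$ on $\Omega$.

\medskip
{\bf Step 2. The wave does not reach the solitons.} Let
$\psi(\tau)=e^{-i\tau\mathsf h}f$. On the box $|x|\le R^{-1/4}$,
$|\xi-(R^4,0)|\le R^{1/2}$ we have $h\le N^{-3}$ by \eqref{happrox}. Up to a
negligible error $f=\Op(\chi_0)f$, where $\chi_0\in S(1)$ is a cutoff to this
box. Hence $\|\mathsf h^7\psi(\tau)\|=\|\mathsf h^7f\|\lesssim N^{-21}$.

Let now $e_1\in S(N^2)$ be supported in
$\Omega\cap\{\min_j(d-\ell_j)\le2\}$. There $h\gtrsim N^{-1}$. Dividing by $h$
term by term, we find $e_1'\in S(N^9)$ with
$\Op(e_1)\equiv\Op(e_1')\mathsf h^7$. Therefore
\begin{equation}\label{wall}
\|\Op(e_1)\psi(\tau)\|\lesssim N^{-12},\quad\forall\tau.
\end{equation}

\medskip
{\bf Step 3. A positive commutator.} The function $\gamma(s)=e^s/(1+e^{-Ls})$
satisfies $\gamma'\ge\gamma$ and $|\gamma^{(n)}|\lesssim L^n\gamma$, and it is
negligible for $s\le-1$. On $\Omega$ set
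\[
F=\gamma(\tilde\rho)\,\gamma(\lambda-4\log R)\le N^2 .
\]
By \eqref{escape} we have $\dot F\ge\frac15R|\xi|^{-2}hF\ge N^{-8}F$, and by
\eqref{happrox}, \eqref{dots} we have $\dot F\in S(\dot F)$. Next,
$\tilde\rho/R$ is homogeneous of degree zero in $(x,\xi)$, and
$|x|\le|\xi|\le2\xi_1$ on $\Omega$. Thus the derivatives of $F$ of order $n$ in
$(x,\xi)$ are $O((LR/|\xi|)^nF)$. The expansion of the commutator of $h$ and $F$
starts with $\dot F$, and its other terms have order $n\ge3$. Relative to
$\dot F$ they are of size
\[
R^{-1}|\xi|^2\big(LR^{5/4}/|\xi|\big)^n\le L^3R^{-1/4},
\]
with the corresponding bounds on derivatives. Let $Q$ be the truncated expansion
minus $N^{-9}F$. Then $Q$ is real, $Q\sim\dot F$ and $Q\in S(Q)$ on $\Omega$.
Starting from $\sqrt Q$ and dividing the successive errors by $2\sqrt Q$, we get
a real symbol $s\in S(\sqrt Q)$ on $\Omega$ whose formal Weyl square equals $Q$
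to any prescribed order.

Let $\chi\in S(1)$, supported in $\Omega$, be a product of cutoffs whose
transition regions are $1\le d-\ell_j\le2$, $-3\le\rho\le-2$,
$R^3\le|\xi|\le2R^3$ and $N\le|\xi|\le2N$. For $\mathsf A=\Op(\chi^2F)$ we obtain
\[
i[\mathsf h,\mathsf A]-N^{-9}\mathsf A\equiv\Op(\chi s)^2+\Op(e_1+e_2+e_3),
\]
where the $e_i\in S(F)$ collect the terms containing a derivative of $\chi$. Here
$e_1$ is as in Step 2. The symbol $e_2$ is supported where $\rho\le-2$ or
$|\xi|\le2R^3$, so it is negligible because $F$ is. Finally $e_3$ is supported in
$|\xi|\ge N$, so $\Op(e_3)\equiv\Op(e_3)P$.

\medskip
{\bf Step 4. Conclusion.} Suppose that $\|P\psi(\tau)\|\le N^{-12}$ on
$[0,N^{10}]$. By Step 3 and \eqref{wall}, the function
$I(\tau)=\langle\mathsf A\psi,\psi\rangle$ satisfies
$I'\ge N^{-9}(I-O(N^{-1}))$. Moreover $I(0)=F(X_0)+o(1)=\frac14+o(1)$. Hence
$I(N^{10})\ge e^N/8$, which contradicts $\|\mathsf A\|\lesssim N^2$.
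\end{proof}

\section{Approximate solutions}\label{sec:app}

We keep the notation of Section \ref{sec:acc}. It is essential below that $B$
does not depend on $K$ or $J$.

\begin{proposition}\label{approx}
There is $B=B(\omega)\ge1$ such that for all $K\ge5$, $J\ge1$ and $R$ large there
are $0\le T\le N^{2B+11}$ and $w\in C^1([0,T];\cS)$ which satisfy, on $[0,T]$ and
for every $m$,
\begin{gather}
\|w(0)\|_{\cH^m}\lesssim N^{-B}R^{4m},\qquad
\|w\|_{\cH^m}+\|\partial_tw\|_{\cH^m}\lesssim N^{11(m+2)},\label{w1}\\
\|i\partial_tw-Hw-|w|^2w\|_{\cH^4}\lesssim N^{-J},\label{w2}\\
\|PU(-T)w(T)\|_{L^2}\ge N^{-2B-13}.\label{w3}
\end{gather}
Moreover $w$ and its space derivatives are uniformly negligible on
$\{|y|\le R/2\}$.
\end{proposition}

Let $\phi(x)$, $\zeta(y)$ be the normalized ground states of $H_x$, $H_y$. Put
\[
\Phi_j=(W(q_j,p_j)\phi)\otimes\zeta,\quad \Phi=\sum_j\Phi_j,\quad
\kappa=\|\Phi_j\|_{L^4}^4,\quad
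\mathbf h=2\sum_j\bar\cT(\Phi_j,\Phi_j,\cdot).
\]
The operator $\mathbf h$ is bounded, self-adjoint and commutes with $H_y$. Since
$e^{-i\pi H_x/2}$ is minus the reflection $x\mapsto-x$, the mean in $\theta_1$
can be taken over $(-\frac\pi4,\frac\pi4)$. Hence
$\mathbf h(\psi\otimes\zeta)=c_0(\mathsf h\psi)\otimes\zeta$ with
$c_0=c_0(\omega)>0$. We also have
\begin{equation}\label{rank}
\bar\cT(\Phi_j,g,\Phi_j)=\kappa\,\overline{\langle g,\Phi_j\rangle}\,\Phi_j .
\end{equation}
Indeed, by \eqref{gal} it suffices to check this for $\phi\otimes\zeta$. If $g$
is a joint eigenfunction of $H_x,H_y$ above the ground state, the left hand side
lies below the ground state by the same amount, and so it vanishes. The
linearization of $\bar\cT-\kappa$ at $\Phi$ is
\[
\cA g=2\bar\cT(\Phi,\Phi,g)+\bar\cT(\Phi,g,\Phi)-\kappa g .
\]

Let $\tau_*=\tau_0/c_0\le N^{11}$ and $M=N^{22}$. Consider smooth functions
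$g:[0,\tau_*]\times(\R/\pi\Z)^2\to\cS$ depending on $R$. We write
$g\in\cO(\alpha)$ if for all indices
\begin{equation}\label{class}
\|\partial_\tau^l\partial_\theta^\gamma H_x^mH_y^ng\|_{L^2}
\lesssim\alpha M^{m+|\gamma|},
\end{equation}
and if at $\tau=0$ the same holds with $R^8$ in place of $M$. Notice that powers
of $H_y$ cost nothing. We write $g\approx g'$ if $g-g'\in\cO(N^{-n})$ for every
$n$. Clearly $\Phi$ and $f\otimes\zeta$ belong to $\cO(1)$. Finally set
$\partial_\omega=\partial_{\theta_1}+\omega\partial_{\theta_2}$.

\begin{lemma}\label{calc}
Let $\alpha,\alpha_i$ be powers of $N$.
\begin{enumerate}
\item If $g_i\in\cO(\alpha_i)$, then
$\cT_\theta(g_1,g_2,g_3)\in\cO(N^C\alpha_1\alpha_2\alpha_3)$.
\item If $g\in\cO(\alpha)$ has mean zero in $\theta$, then
$\partial_\omega^{-1}g\in\cO(N^C\alpha)$.
\item If $F\in\cO(\alpha)$ is independent of $\theta$, there is
$g\in\cO(N^C\alpha)$, independent of $\theta$, with
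$(i\partial_\tau-\cA)g\approx F$.
\item We have $\bar\cT(\Phi)\approx\kappa\Phi$. The function
$\Psi=e^{-i\tau(\mathbf h-\kappa)}(f\otimes\zeta)$ belongs to $\cO(1)$ and
satisfies $(i\partial_\tau-\cA)\Psi\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X$ be a real linear combination of the operators $z_j$ and
$-i\partial_j$. Then
\[
X(g_1\bar g_2g_3)=(Xg_1)\bar g_2g_3-g_1\overline{Xg_2}\,g_3+g_1\bar g_2Xg_3 .
\]
Conjugation by $U_\theta$ preserves this family of operators, so $\cT_\theta$
obeys the same rule. By interpolation in \eqref{class}, each $X$ acting in $x$
costs $M^{1/2}$ (or $R^4$ at $\tau=0$), and each $X$ acting in $y$ costs nothing.
A derivative of $\cT_\theta$ in $\theta$ inserts one factor $H_x$ or $H_y$. We
conclude by $\|\cT_\theta(g_1,g_2,g_3)\|_{L^2}\lesssim\prod\|g_i\|_{\cH^2}$,
which follows from $\cH^2\subset L^6$.

(2) Expand in Fourier series. By \eqref{dio} we lose $\nu+3$ derivatives in
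$\theta$.

(3), (4) Commuting $\mathbf h$ with $x_j$ or $\partial_{x_j}$ differentiates the
Gaussians in its definition. Hence all such iterated commutators are bounded,
uniformly in $R$. By induction and Duhamel's formula,
\[
\|H_x^{m/2}e^{-i\tau\mathbf h}g\|_{L^2}\lesssim
\sum_{l\le m}\langle\tau\rangle^{m-l}\|H_x^{l/2}g\|_{L^2}.
\]
Since $\tau_*^2\le M$ and $[\mathbf h,H_y]=0$, we get $\Psi\in\cO(1)$, and the
Duhamel integral for $\mathbf h-\kappa$ starting at $\tau=0$ maps $\cO(\alpha)$
to $\cO(N^{11}\alpha)$. Here the derivatives in $\tau$, and their better bounds
at $\tau=0$, are read from the equation.

By \eqref{apart}, for $i\ne j$ the product of $U_\theta\Phi_i$ with
$U_\theta\Phi_j$ or with its conjugate is negligible in $\cS$, together with its
$\theta$ derivatives. With \eqref{rank} this gives
\[
\bar\cT(\Phi)\approx\kappa\Phi,\qquad\mathbf h\Phi_j\approx2\kappa\Phi_j,\qquad
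\cA g\approx(\mathbf h-\kappa)g
+\kappa\sum_j\overline{\langle g,\Phi_j\rangle}\Phi_j .
\]
Suppose that $g$ solves $(i\partial_\tau-\mathbf h+\kappa)g=F'$, and that $g(0)$
and $F'$ have negligible products with each $\Phi_j$. By the second relation so
does $g$, and by the third $(i\partial_\tau-\cA)g\approx F'$. This applies to
$\Psi$. It also applies to $F'=F-\sum_j\langle F,\Phi_j\rangle\Phi_j$ with
$g(0)=0$. To finish (3) we add $\sum_jc_j(\tau)\Phi_j$, where
$ic_j'=2\kappa\Re c_j+\langle F,\Phi_j\rangle$ and $c_j(0)=0$. This is solved by
two integrations, first for the real part and then for the imaginary part, so
that $|c_j|\lesssim N^{22}\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $a=N^{-B}$. The function
\[
w_0(t)=ae^{-i\kappa a^2t}U(t)\big(\Phi+G(a^2t,(t,\omega t))\big)
\]
solves \eqref{NLS} up to the error $a^3e^{-i\kappa a^2t}U(t)\cE(G)$, where
\[
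\cE(G)=i(\partial_\tau+a^{-2}\partial_\omega)G+\kappa(\Phi+G)-\cT_\theta(\Phi+G).
\]
Write $\cE=\bar\cE+\tilde\cE$, where $\bar\cE$ is the mean in $\theta$. Given
$G\in\cO(a)$, Lemma \ref{calc} provides two corrections.

(I) Suppose that $\bar\cE\in\cO(\alpha)$ and $\tilde\cE\in\cO(\beta)$, with
$\beta\le N^C$. Add to $G$ the function
$ia^2\partial_\omega^{-1}\tilde\cE\in\cO(a^2N^C\beta)$. This cancels
$\tilde\cE$, and the new error is in $\cO(\alpha+a^2N^C\beta)$.

(II) Suppose that $\cE\in\cO(\alpha)$, with $\alpha\le a^2N^C$. Add to $G$ a
function $g\in\cO(N^C\alpha)$, independent of $\theta$, with
$(i\partial_\tau-\cA)g\approx-\bar\cE$. Since the mean of
$d\cT_\theta(\Phi)g-\kappa g$ is $\cA g$, the new error has
$\bar\cE\in\cO(aN^C\alpha)$ and $\tilde\cE\in\cO(N^C\alpha)$.

We start from $G=a\Psi$. Then $\bar\cE\in\cO(a^2N^C)$ and
$\tilde\cE\in\cO(N^C)$, so after (I) the error is in $\cO(a^2N^C)$. From then
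on, (II) followed by (I) multiplies the size of the error by $aN^C$, with the
same $C$ at each round. We fix $B$ much larger than these finitely many
exponents. After finitely many rounds we reach
\[
G-a\Psi\in\cO(aN^{-13}),\qquad\cE(G)\in\cO(N^{-J}M^{-2}).
\]

Set $T=a^{-2}\tau_*$ and $w=W(q(t),p(t))w_0$, where $(q,p)$ is the classical
orbit with $q(t)=(0,0,R\cos2\omega t,R\sin2\omega t)$. Then \eqref{w1} and
\eqref{w2} follow from \eqref{gal} and \eqref{class}. Since $W$ acts only in $y$
and $P\Phi$ is negligible, Proposition \ref{acc} gives \eqref{w3}. Finally
\eqref{class} and the Sobolev embedding give
$|\partial^\alpha w_0|\lesssim M^{|\alpha|+3}\langle y\rangle^{-n}$ for every
$n$. As $|q(t)|=R$, this proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{shadow}}

This section is independent of the previous two. Cutting off $v$ at
$|z|\sim\Lambda^2$ changes $v$ and $\partial_tv$ by $O(\Lambda^{-n})$ in every
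$\cH^m$, for every $n$. After replacing $\Lambda$ by $\Lambda^4$, we may thus
assume that $v$ is supported in $\cB=\{|z|\le\Lambda\}$ and that
$|\partial_z^\alpha v|+|\partial_z^\alpha\partial_tv|\lesssim
\Lambda^{|\alpha|+1}$. We write $\|\cdot\|_m$ for the norm of
$L^\infty([0,T];\cH^m)$, and
\[
\cD F=-i\int_0^tU(t-t')F(t')\,dt',\qquad\cV g=2|v|^2g+v^2\bar g,\qquad
\cL=i\partial_t-H-\cV .
\]

\subsection{Stabilizing the linearized equation}
Given $n$, let
\[
\Gamma=\{m\in\Lambda^{-1}(\Z+\tfrac12)^4:\ |m|\le n,\ m_4>0\}.
\]
For a family $\sigma=(\sigma_m(t))_{m\in\Gamma}$ we set
\[
\sigma^\sharp=2\Re\sum_{m\in\Gamma}\sigma_m(t)e^{im\cdot z},\qquad
\|\sigma\|=\sum_{m\in\Gamma}\|\sigma_m\|_{W^{1,\infty}(0,T)}.
\]

\begin{lemma}\label{feedback}
For a suitable integer $n\le\Lambda^C$ there is a real linear map
$F\mapsto(g,\sigma)$ such that $g(0)=0$, $\cL g=\sigma^\sharp v+F$ and
\[
\|g\|_0+\|\sigma\|\le\Lambda^C\|F\|_0,\qquad\|g\|_4\le\Lambda^C\|F\|_4 .
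\]
\end{lemma}

\begin{proof}
Let $P_n$ be the projection on the products of Hermite functions whose four
indices are at most $n$. We first claim that
\begin{equation}\label{smoothing}
\|(1-P_n)\cD F\|_{L^2([0,T];H^l(\cB))}\lesssim
\Lambda n^{-1/12}\|F\|_{L^1([0,T];\cH^l)},\quad l=0,4.
\end{equation}
The normalized Hermite function of index $j\ge1$ is $O(j^{-1/12})$ in
$L^\infty(\R)$, see \cite[Theorem 8.91.3]{S}. Suppose that $\psi$ contains only
indices larger than $n$ in the variable $z_i$. The evolution in the other
variables is unitary, so orthogonality in time over each period gives
\[
\int_0^T\|U(t)\psi\|^2_{L^2(|z_i|\le\Lambda)}dt
\lesssim\Lambda^2n^{-1/6}\|\psi\|_{L^2}^2.
\]
The range of $1-P_n$ splits into four such pieces, and Minkowski's inequality
gives the case $l=0$. For $l=4$ we write the derivatives in terms of creation and
annihilation operators. These commute with $U(t)$ up to a phase, and shift one
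index by one.

The functions $e^{im\cdot z}$, $m\in\Lambda^{-1}(\Z+\frac12)^4$, are an
orthogonal basis of $L^2([-\pi\Lambda,\pi\Lambda]^4)$. Let $\Pi$ be the
projection on those with $|m|\le n$. It preserves real functions, and
$\|(1-\Pi)\psi\|_{L^2}\le n^{-1}\|\nabla\psi\|_{L^2}$ if $\psi$ is supported in
$\cB$. We choose
\[
\sigma^\sharp=-\Pi\big(2\Re(\bar vP_ng)\big).
\]
The equation for $g$ is then a bounded perturbation of $i\partial_t-H$ on $L^2$
and on $\cH^4$, so it has a unique solution. It can be written as
\begin{gather*}
(i\partial_t-H-|v|^2)g=\varrho v+F,\\
\varrho=2\Re(\bar v(1-P_n)g)+(1-\Pi)\,2\Re(\bar vP_ng).
\end{gather*}
Let $F'=\cV g+\sigma^\sharp v+F$, so that $g=\cD F'$ and
$\|F'\|_0\lesssim\Lambda^2\|g\|_0+\|F\|_0$. The flow of $H+|v|^2$ is unitary. By
\eqref{smoothing} and $\|\nabla P_ng\|_{L^2}\lesssim n^{1/2}\|g\|_{L^2}$ we get
\[
\|g\|_0\le\Lambda^Cn^{-1/12}\|g\|_0+\Lambda^C\|F\|_0 .
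\]
Splitting $g=P_ng+(1-P_n)g$ in $\cV g$, we get in the same way
\[
\|F'\|_{L^1\cH^4}\le\Lambda^Cn^{-1/12}\|F'\|_{L^1\cH^4}
+\Lambda^Cn^4\|g\|_0+\Lambda\|F\|_4 .
\]
In both inequalities $C$ is independent of $n$. We take for $n$ a power of
$\Lambda$, rounded to an integer, for which the first terms on the right can be
absorbed. This gives both bounds on $g$. The bound on $\sigma$ follows from
$\#\Gamma\le\Lambda^C$ and $\|\partial_tP_ng\|_0\lesssim n\|g\|_0+\|F'\|_0$.
\end{proof}

\subsection{Fast beams}
Let $\Xi=\Lambda^{C_*}$. The exponents $C$ below do not depend on $C_*$, and we
take $C_*$ much larger than all of them. Number the elements of $\Gamma$ by
$j(m)=1,2,\dots$, and set
\[
\xi_m^\pm=4j(m)\,\Xi\,(-m_4/m_1,0,0,1)\pm m/2 .
\]
Then $\xi_m^+-\xi_m^-=m$ and $|\xi_m^+|=|\xi_m^-|$. We call these vectors and
their opposites \emph{admissible}. They satisfy $|\xi|\le\Lambda^C\Xi$ and
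$|\xi_1|,|\xi_4|\ge\Lambda^{-C}\Xi$. We say that a function $F(t,z)$ has
\emph{size} $\alpha$ if $|\partial_z^\gamma F|\lesssim\alpha\Lambda^{|\gamma|}$
on $[0,T]\times\cB$ for every $\gamma$.

\begin{lemma}\label{transit}
Let $F$ be smooth in $z$, supported in $\cB$ and of size $\alpha$. If $\xi$ is
admissible, then $e^{-i\xi\cdot z}\cD(e^{i\xi\cdot z}F)$ has size
$\Lambda^C\Xi^{-1}\alpha$. If we only assume $|\xi_4|\ge\Xi$, then
$|\cD(e^{i\xi\cdot z}F)|\lesssim\Lambda^C\Xi^{-1}\alpha$ on $[0,T]\times\cB$.
\end{lemma}

\begin{proof}
Let $q_j(r)=\xi_j\sin(2\omega_jr)/\omega_j$ and $p_j(r)=\xi_j\cos(2\omega_jr)$.
By \eqref{gal},
\begin{equation}\label{packet}
U(r)(e^{i\xi\cdot z}\psi)=e^{i\xi\cdot z}
e^{i((p(r)-\xi)\cdot z-p(r)\cdot q(r)/2)}(U(r)\psi)(z-q(r)).
\end{equation}
If $\psi$ is supported in $|z|\le3\Lambda$ and
$|\partial^\gamma\psi|\lesssim\Lambda^{|\gamma|}$, the conservation of the
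$\cH^m$ norms gives
\begin{equation}\label{decay}
|\partial^\gamma U(r)\psi(z)|\lesssim
\Lambda^{C+|\gamma|}\langle z/\Lambda\rangle^{-l},\quad\forall\gamma,\ \forall l.
\end{equation}
The second assertion follows, since
$\int_0^T\langle q_4(r)/\Lambda\rangle^{-2}dr\lesssim\Lambda^2/\Xi$.

Next we have $|\sin2r|+|\sin2\omega r|\ge\Lambda^{-C}|r|$ for $|r|\le2\Lambda$.
This is clear for $|r|\le\pi/4$. Otherwise we apply \eqref{dio} to the integers
nearest to $-2\omega r/\pi$ and $2r/\pi$. Hence, for admissible $\xi$,
\begin{equation}\label{noreturn}
|q(r)|\ge\Lambda^{-C}\Xi|r|,\quad|r|\le2\Lambda .
\end{equation}
In particular $|p(r)-\xi|\lesssim|\xi|r^2\le\langle q(r)/\Lambda\rangle^2$. So
the derivatives of the second exponential in \eqref{packet} are absorbed by the
decay in \eqref{decay}. Integration in $r$ gives the first assertion.
\end{proof}

\begin{lemma}\label{beam}
Let $\xi$ be admissible and $J\ge1$. There is a real linear map
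$b\mapsto Z_\xi[b]$, from $W^{1,\infty}(0,T)$ to $C([0,T];\cS)$, such that for
$\|b\|_{W^{1,\infty}}\le1$
\begin{gather}
|Z_\xi[b]-b(t)e^{i(\xi\cdot z-|\xi|^2t)}|\lesssim\Lambda^C\Xi^{-1}
\quad\hbox{on }[0,T]\times\cB,\label{plane}\\
\|Z_\xi[b]\|_l\lesssim\Xi^{2l+2}\quad\forall l,\qquad
\|\cL Z_\xi[b]\|_4\lesssim\Xi^{10-J/2}.\label{beambound}
\end{gather}
\end{lemma}

\begin{proof}
Extend $b$ by constants. Choose $\psi$ supported in $|z|\le3\Lambda$, with
uniformly bounded derivatives, whose integral is $1$ on every line parallel to
$\xi$ which meets $\cB$. The function
\[
Z(t)=2|\xi|\int_{-1}^{T+1}b(t')e^{-i|\xi|^2t'}U(t-t')(e^{i\xi\cdot z}\psi)\,dt'
\]
solves $(i\partial_t-H)Z=0$. By \eqref{packet},
\[
e^{-i(\xi\cdot z-|\xi|^2t)}Z=2|\xi|\int_{t-T-1}^{t+1}
b(t-r)e^{i\vartheta}(U(r)\psi)(z-q(r))\,dr,
\]
where
$\vartheta=|\xi|^2r-p\cdot q/2+(p-\xi)\cdot z=O(|\xi|^2|r|^3+\Lambda|\xi|r^2)$
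on $\cB$. As in Lemma \ref{transit}, this function has size $\Lambda^C$. Let us
replace $b(t-r)e^{i\vartheta}U(r)\psi$ by $b(t)\psi$. By \eqref{noreturn} and by
\eqref{decay} for $\psi$ and $\Lambda^{-2}H\psi$, the error on $\cB$ is at most
\[
\Lambda^C\Xi\int_\R(|r|+\Xi r^2+\Xi^2|r|^3)
\langle\Lambda^{-C}\Xi r\rangle^{-5}dr\le\Lambda^{C}\Xi^{-1}.
\]
Both $\psi(z-q(r))$ and $\psi(z-2\xi r)$ vanish on $\cB$ unless
$|r|\le\Lambda^C/\Xi$, and $q(r)=2\xi r+O(|\xi||r|^3)$. Since
$2|\xi|\int\psi(z-2\xi r)\,dr=1$ on $\cB$, we see that $Z$ satisfies
\eqref{plane}.

Now set $Z_\xi[b]=\sum_{j=0}^J(\cD\cV)^jZ$, so that
$\cL Z_\xi[b]=-\cV(\cD\cV)^JZ$. By Lemma \ref{transit} and induction,
$(\cD\cV)^jZ=e^{i\xi\cdot z}a_j^++e^{-i\xi\cdot z}a_j^-$, where $a_j^\pm$ have
size $\Lambda^C(\Lambda^C/\Xi)^j$. Since $v$ is supported in $\cB$, this gives
\eqref{plane} and \eqref{beambound}.
\end{proof}

\subsection{The fixed point argument}
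Let $\delta=\Xi^{-3k-50}$ and $E=i\partial_tv-Hv-|v|^2v$. We fix $J$ and $A$,
depending only on $k$ and $\omega$, so large that $\Xi^{11-J/2}\le\delta^2$ and
$\|E\|_4\le\delta^3$. For a family $\beta=(\beta_m)_{m\in\Gamma}$ put
\begin{gather*}
\cZ=\delta\sum_{m\in\Gamma}\big(Z_{\xi_m^-}[1]+Z_{\xi_m^+}[\beta_m]\big),\\
\cZ_0=\delta\sum_{m\in\Gamma}e^{i(\xi_m^-\cdot z-|\xi_m^-|^2t)}
\big(1+\beta_m(t)e^{im\cdot z}\big).
\end{gather*}
For $\|\beta\|\le1$ we have $\cZ-\cZ_0=O(\delta\Lambda^C/\Xi)$ on $\cB$, by
\eqref{plane}. Let $\cQ(\eta)=2|\eta|^2v+\eta^2\bar v$ be the quadratic part of
the nonlinearity at $v$. Then
\[
\cQ(\cZ_0)=\mu v+2\delta^2\beta^\sharp v+2\delta^2\sum_m|\beta_m|^2v+X,
\qquad\mu=2\delta^2\#\Gamma .
\]
Here $X$ is a sum of at most $\Lambda^C$ terms $\delta^2c(t)e^{i\xi\cdot z}v$ or
$\delta^2c(t)e^{i\xi\cdot z}\bar v$ with $|\xi_4|\ge\Xi$. Each $c$ is a bounded
function times a monomial of degree at most two in $\beta,\bar\beta$. We set
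$Y=\cD X$ and look for a solution of the form
\[
u=e^{-i\mu t}(v+\eta),\qquad\eta=\cZ+Y+g,\qquad g(0)=0 .
\]
The equation is $\cL\eta=\cQ(\eta)+|\eta|^2\eta-\mu(v+\eta)-E$. Since
$\cL Y=X-\cV Y$, it reads
\begin{equation}\label{fixed}
\cL g=2\delta^2\beta^\sharp v+F_1+F_2,
\end{equation}
where
\begin{align*}
F_1&=2\delta^2\sum_m|\beta_m|^2v+\cV Y+\cQ(\cZ)-\cQ(\cZ_0),\\
F_2&=\cQ(\eta)-\cQ(\cZ)+|\eta|^2\eta-\mu\eta-\cL\cZ-E .
\end{align*}

Consider the set of pairs $(g,\beta)$ with $g\in C([0,T];L^2)$,
$\|g\|_4\le\delta^2\Xi^{25}$ and $\|\beta\|\le\Xi^{-1/2}$. It is complete for the
distance $\delta^{-2}\|g-g'\|_0+\|\beta-\beta'\|$. On this set
$\|\cZ\|_4\le\delta\Xi^{11}$ and $\|Y\|_4\le\delta^2\Xi^{11}$. We estimate
$\cV Y$ in $L^2$ by the second part of Lemma \ref{transit}, and we use that
$\cH^4$ is an algebra contained in $L^\infty$. This gives
\[
\|F_1\|_0\le\delta^2\Lambda^C\Xi^{-1},\qquad\|F_1\|_4\le\delta^2\Xi^{23},\qquad
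\|F_2\|_4\le\delta^3\Xi^{40}.
\]
The maps $F_1,F_2$ are polynomial in $(g,\beta)$, and $F_1$ does not depend on
$g$. So the same estimates show that $\delta^{-2}F_1$ and $\delta^{-2}F_2$ are
Lipschitz with values in $L^\infty L^2$, with constants $\Lambda^C\Xi^{-1/2}$ and
$\delta\Xi^{40}$.

Let $(\tilde g,\sigma)$ be given by Lemma \ref{feedback} for $F=F_1+F_2$. By the
above bounds, $(g,\beta)\mapsto(\tilde g,\sigma/(2\delta^2))$ maps our set into
itself and is a contraction. Its fixed point solves \eqref{fixed}. We obtain a
solution $u\in L^\infty([0,T];\cH^4)$ with datum $v(0)+\cZ(0)\in\cS$, and by
uniqueness it is the Schwartz solution with this datum. Finally
$\|\cZ(0)\|_{\cH^k}\le\delta\Xi^{2k+3}$ and $\|u-v\|_0\le\delta\Xi^{12}$. Both
are $o(\Lambda^{-k})$, and Theorem \ref{shadow} is proved. \qed

\section{Proof of Theorems \ref{main} and \ref{instab}}

We first check that \eqref{subpol} also controls the weights.

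\begin{lemma}\label{weights}
If $u$ is subpolynomial, then $\|u(t)\|_{\cH^m}=O(t^\varepsilon)$ for all $m$ and
all $\varepsilon>0$.
\end{lemma}

\begin{proof}
For $m=1$ this follows from the conservation of energy. Assume it for $m-1$. The
Sobolev embedding and interpolation on unit balls give
$\|\langle z\rangle^{1/2}u\|_{L^\infty}^2\lesssim\|u\|_{\cH^1}\|u\|_{H^6}$.
Hence, for every $\varepsilon>0$,
\[
\||u|^2u\|_{\cH^m}\lesssim\|u\|_{H^{m+3}}^3
+\|\langle z\rangle^{1/2}u\|_{L^\infty}^2\|u\|_{\cH^{m-1}}=O(t^\varepsilon).
\]
For $t_j=\pi/(4\omega_j)$ we have
$\omega_j^m\|z_j^mu(t)\|_{L^2}=\|\partial_j^mU(t_j)u(t)\|_{L^2}$. By Duhamel's
formula on $[t,t+t_j]$, this is at most $\|u(t+t_j)\|_{H^m}+O(t^\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
Let $B$ be as in Proposition \ref{approx} and $s_0=4B+30$. Fix $k\ge1$ and let
$A$ be given by Theorem \ref{shadow}. We take
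\[
K=4k+1,\qquad\Lambda=N^{2B+30},\qquad J>(2B+30)A,
\]
and we let $w$, $T$ be given by Proposition \ref{approx}. By Lemma
\ref{weights}, all the norms $\cH^m$ of $u$ and $\partial_tu$ are $O(\Lambda)$ on
$[0,T]$. In particular $u$ and its derivatives are negligible on
$\{|y|\ge R/2\}$, while $w$ and its derivatives are negligible on the complement.
Hence $|u+w|^2(u+w)-|u|^2u-|w|^2w$ is negligible in $\cH^4$.

By \eqref{w1} and \eqref{w2}, Theorem \ref{shadow} applies to $v=u+w$ for $R$
large. The resulting solution $\tilde u$ satisfies
\[
\|\tilde u(0)-u(0)\|_{\cH^k}\lesssim N^{-B}R^{4k}+\Lambda^{-k}\lesssim R^{-1}.
\]
On the other hand $\|PU(-T)g\|_{L^2}\lesssim N^{-s}\|g\|_{\cH^s}$ for every
$s\ge0$. Thus $PU(-T)u(T)$ is negligible. By \eqref{w3} and
$\|\tilde u(T)-v(T)\|_{L^2}\le\Lambda^{-1}$ we get
\[
\|\tilde u(T)\|_{\cH^{s_0}}\gtrsim N^{s_0-2B-13}\gtrsim N^6(1+T).
\]
We conclude by letting $k\to\infty$, with $R$ large enough for each $k$.
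\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By continuity of the flow, the sets
\[
\mathcal F_n=\{u_0\in\cS:\ \|u(t)\|_{\cH^{s_0}}\le n(1+t)\ \ \forall t\ge0\}
\]
are closed, so their boundaries are nowhere dense. By Lemma \ref{weights}, the
datum of a subpolynomial solution lies in some $\mathcal F_n$. By Theorem
\ref{instab} it is not an interior point. Therefore
$\mathcal G=\cS\setminus\bigcup_n\partial\mathcal F_n$ is a dense $G_\delta$ set
on which \eqref{subpol} fails.

For $u_0\in\mathcal G$ there are thus $s_1,\varepsilon>0$ such that
$\limsup_{t\to+\infty}t^{-\varepsilon}\|u(t)\|_{H^{s_1}}=\infty$. By
interpolation with the conserved mass,
$\|u(t)\|_{H^s}\gtrsim\|u(t)\|_{H^{s_1}}^{s/s_1}$ for $s\ge s_1$. This gives the
theorem with $\alpha=\varepsilon/s_1$.
\end{proof}

\end{document}
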